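\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\C}{{\sf Ch}}
\newcommand{\Lb}{{\rm Lip}_{\rm bs}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Order preserving resolvents\\ and the tensorization of Cheeger energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an elementary proof of the tensorization theorem of Ambrosio, Pinamonti and Speight. First we
bound the Cheeger energy of a product from above, by applying in one variable the nonlinear resolvent
of one factor. Then we bound it from below, by splitting a supremum over a product of balls. Neither
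step needs the doubling or the Poincar\'e assumption, so the theorem is obtained for arbitrary complete
and separable factors.
\end{abstract}

\section{Introduction}

This paper is concerned with Sobolev functions on the product
$$
(Z,d,\mm)=\Bigl(X\times Y,\sqrt{d_X^2+d_Y^2},\,\mm_X\times\mm_Y\Bigr)
$$
of two metric measure spaces. Write $f^y=f(\cdot,y)$ and $f^x=f(x,\cdot)$. The tensorization problem
asks whether the Cheeger energy $\C$ of $Z$ agrees on the whole of $L^2(Z,\mm)$ with
\begin{equation}\label{eq:J}
J(f):=\int_Y\C_X(f^y)\,d\mm_Y(y)+\int_X\C_Y(f^x)\,d\mm_X(x),
\end{equation}
and whether every $f\in H^{1,2}(Z,d,\mm)$ satisfies
\begin{equation}\label{eq:factor}
|\nabla f|_*^2(x,y)=|\nabla f^y|_*^2(x)+|\nabla f^x|_*^2(y)\qquad\text{for $\mm$-a.e. $(x,y)\in Z$.}
\end{equation}

Ambrosio, Gigli and Savar\'e \cite{AGS11b} obtained the inequality $\geq$ in \eqref{eq:factor} for all
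spaces, by means of the Hopf--Lax formula and gradient flows, and the equality under Riemannian curvature
bounds. The main theorem of Ambrosio, Pinamonti and Speight \cite[Theorem~3.4]{APS} answers both questions
positively when the two factors are doubling and support a $(1,2)$-Poincar\'e inequality. Besides the tools
of \cite{AGS11b}, its proof uses Cheeger's theory \cite{Chee}, maximal functions, a Rellich theorem and
eigenfunction expansions.

Later, Gigli and Han \cite{GiHa} treated products with an interval. Ghinassi, Giri and Negrini \cite{GGN}
assumed doubling and Poincar\'e for one factor only, and proved \eqref{eq:factor} up to a multiplicative
constant. Eriksson-Bique, Rajala and Soultanis \cite{ERSa} proved the exact identity when the other factor
has a weak differentiable structure. The shortest route to \cite[Theorem~3.4]{APS} known to us, and the work
closest to ours, is their second paper \cite{ERSb}. There a finite dimensional differentiable structure yields
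Dirichlet forms comparable to $\C_X$ and $\C_Y$, the linear theory of \cite{BoHi} yields the density of tensor
products, and the gradients are compared through the curvewise representation of \cite{EBS} and the density in
energy of Lipschitz functions.

Our proof has two independent parts.

\smallskip\noindent
(a) To show $\C\leq J$ we apply to each slice $f^y$ the resolvent $T$ of $\C_X$. This does not increase the
energy in $x$. The new observation is that it does not increase the energy in $y$ either. Indeed, although $T$
is nonlinear, it preserves order and is $1$-Lipschitz, so that its differential is a \emph{positive} linear
contraction of $L^2$. A mollification in $\R^N$ makes this rigorous and produces finite sums of products of
Lipschitz functions, see Proposition~\ref{prop:upper}.

\smallskip\noindent
(b) To show $\geq$ in \eqref{eq:factor} we maximize a Lipschitz function over a product of two small balls, one
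variable at a time. In the limit the two increments are upper gradients of the slices, see
Proposition~\ref{prop:lower}.

\smallskip
No differentiable structure, auxiliary quadratic form, test plan or modulus of curves is involved. Since
doubling and Poincar\'e play no role either, we obtain the theorem for all factors
(Theorem~\ref{thm:main}), a case described as open in \cite{ERSa,ERSb,GGN}. The other two tensorization
theorems of \cite{APS} follow as well, see Remark~\ref{rem:others}.

Section~\ref{sec:prelim} contains three known facts about a single space, and Section~\ref{sec:tenso}
contains the proof. From the theory of metric Sobolev spaces we take for granted only the basic properties of
the minimal relaxed slope. The comparison with upper gradients used in (b) could also be quoted, but the case
we need has a short proof, which is given in the appendix.

\section{Notation and preliminaries}\label{sec:prelim}

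Metric spaces are complete and separable. Measures are Borel, nonzero and finite on bounded sets. We write
$\|\cdot\|$ for $L^2$ norms and $\Lb(X)$ for the Lipschitz functions with bounded support. The slope of $u$ is
$$
|\nabla u|(x):=\limsup_{x'\to x}\frac{|u(x')-u(x)|}{d(x',x)},
$$
with value $0$ at isolated points. In this section and in the appendix, $(X,d,\mm)$ is a single space and
$\C$ is its Cheeger energy.

\subsection{Cheeger energy and relaxed slopes}

For $u\in L^2(X,\mm)$ one sets
$$
\C(u):=\inf\Bigl\{\liminf_{n\to\infty}\int_X|\nabla u_n|^2\,d\mm:\ u_n\in\Lb(X),\ \|u_n-u\|\to0\Bigr\}
$$
and $H^{1,2}(X,d,\mm):=\{\C<\infty\}$. Multiplication by cutoff functions shows that $\C$ is unchanged if, as
in \cite{APS}, the $u_n$ are only required to be Lipschitz on bounded sets. The functional $\C$ is convex,
$2$-homogeneous and lower semicontinuous. On its domain $\C(u)=\int_X|\nabla u|_*^2\,d\mm$, where
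$|\nabla u|_*$ is the minimal relaxed slope. One has $|\nabla u|_*\leq|\nabla u|$ when $u$ is Lipschitz on bounded
sets, and (see \cite[Section~4.1]{AGS11a}, \cite{AILP}):
\begin{itemize}
\item[(R1)] for all $u\in H^{1,2}$ there are $u_n\in\Lb(X)$ with $u_n\to u$ and
$|\nabla u_n|\to|\nabla u|_*$ in $L^2$;
\item[(R2)] if $u_n\in H^{1,2}$, $u_n\to u$ in $L^2$ and $|\nabla u_n|_*\leq G_n$, with $G_n\to G$ weakly in
$L^2$, then $u\in H^{1,2}$ and $|\nabla u|_*\leq G$ $\mm$-a.e.
\end{itemize}
Call \emph{weight} a Borel function $\omega$ with $0<\inf\omega\leq\sup\omega<\infty$. By (R2) and weak
compactness, for each weight the functional
\begin{equation}\label{eq:weighted}
u\mapsto\int_X\omega|\nabla u|_*^2\,d\mm\qquad\text{(equal to $\infty$ outside $H^{1,2}$)}
\end{equation}
is lower semicontinuous in $L^2$. The choices $\omega=1$ and $\omega=1+\chi_A$ show that
$u\mapsto\int_A|\nabla u|_*^2\,d\mm$ is Borel on $H^{1,2}\subset L^2$ for every Borel set $A$. Hence
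$u\mapsto|\nabla u|_*^2$ is a Borel map into the separable space $L^1$. In particular the two terms on the right
of \eqref{eq:factor} have jointly measurable versions, and we always use these.

\subsection{Upper gradients}

A Borel function $G:X\to[0,\infty]$ is an \emph{upper gradient} of $u$ if
\begin{equation}\label{eq:ug}
u(\gamma_\ell)-u(\gamma_0)\leq\int_0^\ell G(\gamma_t)\,dt
\qquad\text{for all $1$-Lipschitz curves $\gamma:[0,\ell]\to X$.}
\end{equation}
Since curves can be reversed, the same bound then holds for $|u(\gamma_\ell)-u(\gamma_0)|$. The next statement
is a special case of the identification theorems of \cite{AGS11a,AGS12,EB}. It is proved in the appendix.

\begin{proposition}\label{prop:ug}
If $G$ is a bounded upper gradient of $u\in\Lb(X)$, then $|\nabla u|_*\leq G$ $\mm$-a.e.
\end{proposition}

\subsection{The resolvent}\label{ssec:res}

Fix $\lambda>0$. For $u\in L^2(X,\mm)$ let $Tu$ be the unique minimizer in $L^2(X,\mm)$ of
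$$
I_u(w):=\C(w)+\lambda^2\|w-u\|^2 .
$$
We also set
$$
E(u):=\min_w\sqrt{I_u(w)},\qquad
p(w,u):=\Bigl(\int_X|\nabla w|^2\,d\mm+\lambda^2\|w-u\|^2\Bigr)^{1/2}\quad\text{for $w\in\Lb(X)$.}
$$
Then $p$ is a seminorm on $\Lb(X)\times L^2(X,\mm)$, both $p$ and $E$ are $\lambda$-Lipschitz in $u$, and
$E\leq\sqrt{\C}$. The following properties of $T$ are classical, see \cite{Mo} and \cite{CiGr}.

\begin{lemma}\label{lem:res}
The map $T$ is $1$-Lipschitz in $L^2(X,\mm)$, and $u\leq u'$ implies $Tu\leq Tu'$.
\end{lemma}
\begin{proof}
We first check that
\begin{equation}\label{eq:submod}
\C(w\wedge w')+\C(w\vee w')\leq\C(w)+\C(w').
\end{equation}
If $w,w'\in\Lb(X)$ and $c>0$, the functions $w\wedge(w'+c)$ and $(w-c)\vee w'$ belong to $\Lb(X)$. Their squared
slopes add up to $|\nabla w|^2+|\nabla w'|^2$ on the open set $\{w-w'\neq c\}$, which has full measure for all
but countably many $c$. We get \eqref{eq:submod} by lower semicontinuity, letting $c\downarrow0$ and then
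using (R1).

Now let $w=Tu$ and $w'=Tu'$. Strong convexity gives $I_u(w')\geq I_u(w)+\lambda^2\|w-w'\|^2$. Adding the symmetric
inequality we find $\|w-w'\|^2\leq\langle w-w',u-u'\rangle$, so $T$ is $1$-Lipschitz. If $u\leq u'$, then
$$
(w-u)^2+(w'-u')^2-(w\wedge w'-u)^2-(w\vee w'-u')^2=2(w-w')^+(u'-u)\geq0 .
$$
With \eqref{eq:submod} this gives $I_u(w\wedge w')+I_{u'}(w\vee w')\leq I_u(w)+I_{u'}(w')$. Thus $w\wedge w'$
minimizes $I_u$, and so it equals $w$.
\end{proof}

\section{Tensorization for arbitrary factors}\label{sec:tenso}

We return to the product $(Z,d,\mm)$ and denote by $\C$, $\C_X$, $\C_Y$ the Cheeger energies of $Z$, $X$, $Y$.
The two integrals in \eqref{eq:J} are called $J_X(f)$ and $J_Y(f)$ respectively. When $J(f)<\infty$ we put
$$
g_f(x,y):=\sqrt{|\nabla f^y|_*^2(x)+|\nabla f^x|_*^2(y)},\qquad\text{so that}\qquad J(f)=\int_Zg_f^2\,d\mm .
$$

\begin{theorem}[Tensorization]\label{thm:main}
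For any two metric measure spaces $(X,d_X,\mm_X)$ and $(Y,d_Y,\mm_Y)$ one has $\C=J$ on $L^2(Z,\mm)$. In
particular, $f\in L^2(Z,\mm)$ belongs to $H^{1,2}(Z,d,\mm)$ if and only if $J(f)<\infty$. In that case
\eqref{eq:factor} holds.
\end{theorem}

The two inequalities are treated separately and combined at the end of the section.

\subsection{The upper bound}

Let ${\cal T}\subset\Lb(Z)$ be the space of finite sums $F(x,y)=\sum_kw_k(x)h_k(y)$ with $w_k\in\Lb(X)$ and
$h_k\in\Lb(Y)$. For such a sum,
$$
F(x',y')-F(x,y)=\bigl(F(x',y)-F(x,y)\bigr)+\bigl(F(x,y')-F(x,y)\bigr)+O\bigl(d_X(x,x')\,d_Y(y,y')\bigr).
$$
By the Cauchy--Schwarz inequality, the slope of $F$ is therefore bounded everywhere by the cartesian slope
of \cite{APS}:
\begin{equation}\label{eq:cart}
|\nabla F|^2(x,y)\leq|\nabla F|_c^2(x,y):=|\nabla F^y|^2(x)+|\nabla F^x|^2(y)\qquad\forall F\in{\cal T}.
\end{equation}

Given disjoint Borel sets $A_1,\dots,A_N\subset X$ of finite positive measure, the functions
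$\varphi_i:=\mm_X(A_i)^{-1/2}\chi_{A_i}$ are orthonormal and nonnegative. We identify $a\in\R^N$ with
$\sum_ia_i\varphi_i$, so that Euclidean $\R^N$ becomes a subspace of $L^2(X,\mm_X)$. Let $T$, $E$, $p$ be the
objects of Section~\ref{ssec:res} for the factor $X$.

\begin{lemma}[Smoothing of the resolvent]\label{lem:key}
For all $\lambda,\delta>0$ there are functions $w_k\in\Lb(X)$ and a locally finite smooth partition of unity
$(\theta_k)$ of $\R^N$ such that $\Phi(a):=\sum_k\bigl(\theta_k(a)-\theta_k(0)\bigr)w_k$ satisfies, for all
$a,b\in\R^N$,
\begin{align}
p(\Phi(a),a)&\leq E(a)+\delta,\label{eq:key1}\\
\Bigl\|\sum_{i=1}^Nb_i\,|\partial_i\Phi(a)|\Bigr\|&\leq(1+\delta)\|b\|.\label{eq:key2}
\end{align}
Here $|\partial_i\Phi(a)|$ is the pointwise absolute value of the function $\partial_i\Phi(a)$ on $X$.
\end{lemma}
\begin{proof}
Let $\eps:=\delta/(8\lambda+2)$, let $\rho$ be a smooth probability density on $\R^N$ supported in $B_\eps(0)$,
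and let $T_\eps:=\rho*(T|_{\R^N})$, a smooth map from $\R^N$ to $L^2(X,\mm_X)$. By Lemma~\ref{lem:res} this
map is $1$-Lipschitz and, since $\varphi_i\geq0$, it satisfies $\partial_iT_\eps(a)\geq0$ $\mm_X$-a.e. Hence
\begin{equation}\label{eq:positive}
\Bigl\|\sum_ib_i\,|\partial_iT_\eps(a)|\Bigr\|=\Bigl\|\sum_ib_i\,\partial_iT_\eps(a)\Bigr\|\leq\|b\| .
\end{equation}

It remains to replace the values of $T$ by Lipschitz functions. Fix $\eta\in(0,\eps)$ with
$2\eta\sum_i\|\partial_i\rho\|_{L^1}\leq\delta$, and partition $\R^N$ into a grid of cubes $Q_k$ with diameter
$\eta$ and centers $a^k$. By (R1) there are $w_k\in\Lb(X)$ with
$$
\|w_k-Ta^k\|\leq\eta,\qquad p(w_k,a^k)\leq E(a^k)+\eps .
$$
Put $S:=\sum_k\chi_{Q_k}w_k$, $\theta_k:=\rho*\chi_{Q_k}$ and $\Psi:=\rho*S=\sum_k\theta_kw_k$, so that
$\Phi=\Psi-\Psi(0)$. Since $\|S(a)-Ta\|\leq2\eta$ for all $a\in\R^N$, we have
$$
\|\partial_i\Phi(a)-\partial_iT_\eps(a)\|=\bigl\|\bigl(\partial_i\rho*(S-T)\bigr)(a)\bigr\|
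\leq2\eta\|\partial_i\rho\|_{L^1},
$$
and \eqref{eq:key2} follows from \eqref{eq:positive}.

If $\theta_k(a)\neq0$ then $\|a-a^k\|\leq2\eps$, whence $p(w_k,a)\leq E(a)+(4\lambda+1)\eps=E(a)+\delta/2$.
By convexity, $p(\Psi(a),a)\leq E(a)+\delta/2$. As $E(0)=0$, the triangle inequality
$p(\Phi(a),a)\leq p(\Psi(a),a)+p(\Psi(0),0)$ gives \eqref{eq:key1}.
\end{proof}

Approximation by tensor products is also the strategy of \cite{APS,ERSb}, and averages over cells of one factor
appear in \cite{GiHa,GGN}. In those papers the approximation comes from a linear procedure. Here the averages
are recombined by the nonlinear map $\Phi$, which is why the cells need no geometric property.

\begin{proposition}\label{prop:upper}
If $f\in L^2(Z,\mm)$ and $J(f)<\infty$, there are $F_\lambda\in{\cal T}$ such that
$$
\lim_{\lambda\to\infty}\|F_\lambda-f\|=0,\qquad
\limsup_{\lambda\to\infty}\int_Z|\nabla F_\lambda|_c^2\,d\mm\leq J(f).
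$$
\end{proposition}
\begin{proof}
Fix $\lambda>0$. Linear combinations of characteristic functions of rectangles are dense in $L^2(Z,\mm)$. So we
can choose $A_1,\dots,A_N$ in such a way that $f$ is at distance less than $\lambda^{-2}$ from its orthogonal
projection
$$
\sum_i\varphi_i(x)h_i(y),\qquad\text{where}\quad h_i:=\mm_X(A_i)^{-1/2}\int_{A_i}f^x\,d\mm_X(x).
$$
Jensen's inequality for the convex, lower semicontinuous and $2$-homogeneous functional $\C_Y$ gives
$\C_Y(h_i)\leq\int_{A_i}\C_Y(f^x)\,d\mm_X(x)$. Approximating each $h_i$ by (R1), we find $v_i\in\Lb(Y)$ such that
$v(x,y):=\sum_i\varphi_i(x)v_i(y)$ satisfies
\begin{equation}\label{eq:v}
\|v-f\|\leq\lambda^{-2},\qquad\sum_i\int_Y|\nabla v_i|^2\,d\mm_Y\leq J_Y(f)+\lambda^{-1}.
\end{equation}
Under our identification, $v^y=(v_1(y),\dots,v_N(y))\in\R^N$. Let $B$ be the union of the supports of the $v_i$,
choose $\delta\in(0,\lambda^{-1})$ with $\delta\,\mm_Y(B)^{1/2}\leq\lambda^{-1}$, take $\Phi$ from
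Lemma~\ref{lem:key} and define $F=F_\lambda$ by
$$
F(x,y):=\Phi(v^y)(x)=\sum_k\bigl(\theta_k(v^y)-\theta_k(0)\bigr)w_k(x).
$$
The map $y\mapsto v^y$ is bounded, Lipschitz and zero outside $B$. Hence the sum is finite and $F\in{\cal T}$.

\emph{The variable $x$.} For $y\notin B$ both $F^y$ and $v^y$ vanish. So \eqref{eq:key1} gives, for
$\mm_Y$-a.e. $y$,
$$
p(F^y,v^y)\leq E(v^y)+\delta\chi_B(y)\leq\sqrt{\C_X(f^y)}+\lambda\|v^y-f^y\|+\delta\chi_B(y).
$$
Taking norms in $L^2(Y,\mm_Y)$ we obtain
\begin{equation}\label{eq:xest}
\int_Z|\nabla F^y|^2(x)\,d\mm+\lambda^2\|F-v\|^2\leq\bigl(\sqrt{J_X(f)}+2\lambda^{-1}\bigr)^2 .
\end{equation}

\emph{The variable $y$.} For each $x$ the real function $a\mapsto\Phi(a)(x)$ is smooth, and therefore
$$
|\nabla F^x|(y)\leq\sum_i|\nabla v_i|(y)\,\bigl|\partial_i\Phi(v^y)(x)\bigr| .
$$
We square, integrate in $x$ using \eqref{eq:key2} with $b_i=|\nabla v_i|(y)$, and then integrate in $y$. By
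\eqref{eq:v},
\begin{equation}\label{eq:yest}
\int_Z|\nabla F^x|^2(y)\,d\mm\leq(1+\lambda^{-1})^2\bigl(J_Y(f)+\lambda^{-1}\bigr).
\end{equation}
As $\lambda\to\infty$, \eqref{eq:v} and \eqref{eq:xest} give $F_\lambda\to f$, and the sum of \eqref{eq:xest}
and \eqref{eq:yest} gives the energy bound.
\end{proof}

\subsection{The lower bound}

The idea of moving in the two factors with prescribed speeds $\alpha,\beta$ is taken from
\cite[Proposition~2.1]{ERSb}. We combine it with an optimization in one variable at a time, as is done for the
Hopf--Lax formula in \cite{AGS11b}, and with a passage from discrete to true upper gradients in the spirit
of \cite{AmCoDi}.

\begin{proposition}\label{prop:lower}
If $f\in\Lb(Z)$, then $g_f\leq|\nabla f|$ $\mm$-a.e. in $Z$.
\end{proposition}
\begin{proof}
Let $L$ be the Lipschitz constant of $f$ and fix $\alpha,\beta>0$ with $\alpha^2+\beta^2=1$. For
$r\in\{1,\frac12,\frac13,\dots\}$ define, using open balls,
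$$
f_r(x,y):=\sup_{y'\in B_{\beta r}(y)}f(x,y'),\qquad \hat f_r(x,y):=\sup_{x'\in B_{\alpha r}(x)}f_r(x',y).
$$
Both functions are lower semicontinuous, and $f_r$ is $L$-Lipschitz in $x$. The Borel functions
$$
G_r:=\frac{\hat f_r-f_r}{\alpha r},\qquad H_r:=\frac{f_r-f}{\beta r},\qquad
G:=\limsup_{r\to0}G_r,\qquad H:=\liminf_{r\to0}H_r
$$
take values in $[0,L]$. Since $B_{\alpha r}(x)\times B_{\beta r}(y)\subset B_r((x,y))$, we have
\begin{equation}\label{eq:GH}
\alpha G+\beta H\leq\limsup_{r\to0}\frac{\hat f_r-f}{r}\leq|\nabla f|\qquad\text{everywhere in $Z$.}
\end{equation}

For each $x$, the function $H(x,\cdot)$ is an upper gradient of $f^x$. Indeed, if $\gamma:[0,\ell]\to Y$ is
$1$-Lipschitz, then $\gamma_{t+\beta r}$ lies in the closure of $B_{\beta r}(\gamma_t)$, so that
$f(x,\gamma_{t+\beta r})-f(x,\gamma_t)\leq\beta rH_r(x,\gamma_t)$. Hence the derivative of the Lipschitz function
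$t\mapsto f(x,\gamma_t)$ is at most $H(x,\gamma_t)$ for a.e. $t$.

For each $y$, the function $G(\cdot,y)$ is an upper gradient of $f^y$. Indeed, if $\gamma:[0,\ell]\to X$ is
$1$-Lipschitz, we have in the same way $f_r(\gamma_{t+\alpha r},y)-f_r(\gamma_t,y)\leq\alpha rG_r(\gamma_t,y)$.
Integration over $[0,\ell-\alpha r]$ gives
$$
\frac1{\alpha r}\int_{\ell-\alpha r}^{\ell}f_r(\gamma_t,y)\,dt-\frac1{\alpha r}\int_0^{\alpha r}f_r(\gamma_t,y)\,dt
\leq\int_0^\ell G_r(\gamma_t,y)\,dt .
$$
As $r\to0$ the left hand side tends to $f(\gamma_\ell,y)-f(\gamma_0,y)$, because $f_r\to f$ uniformly. By
Fatou's lemma applied to $L-G_r$, the upper limit of the right hand side is at most
$\int_0^\ell G(\gamma_t,y)\,dt$.

Now Proposition~\ref{prop:ug}, Fubini's theorem and \eqref{eq:GH} yield
$$
\alpha|\nabla f^y|_*(x)+\beta|\nabla f^x|_*(y)\leq|\nabla f|(x,y)\qquad\text{for $\mm$-a.e. $(x,y)\in Z$.}
$$
We conclude by taking the supremum over a countable dense set of pairs $(\alpha,\beta)$.
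\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:upper} and \eqref{eq:cart} give $\C\leq J$ on $L^2(Z,\mm)$.

Conversely, let $f\in H^{1,2}(Z,d,\mm)$ and let $f_n\in\Lb(Z)$ be as in (R1). Passing to a subsequence, we may
assume that $f_n^y\to f^y$ and $f_n^x\to f^x$ in $L^2$ for a.e. $y$ and a.e. $x$. Let $\omega$ be a weight on $Z$.
We use the lower semicontinuity of \eqref{eq:weighted} on each slice, Fatou's lemma and
Proposition~\ref{prop:lower}. With $\omega=1$ they show that $J(f)<\infty$, and in general they give
\begin{equation}\label{eq:fatou}
\int_Z\omega g_f^2\,d\mm\leq\liminf_{n\to\infty}\int_Z\omega g_{f_n}^2\,d\mm
\leq\lim_{n\to\infty}\int_Z\omega|\nabla f_n|^2\,d\mm=\int_Z\omega|\nabla f|_*^2\,d\mm .
\end{equation}
Taking $\omega=\eps+\chi_A$ with $A$ Borel and letting $\eps\downarrow0$, we get $g_f\leq|\nabla f|_*$ $\mm$-a.e.
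Since $\int_Z|\nabla f|_*^2\,d\mm=\C(f)\leq J(f)=\int_Zg_f^2\,d\mm$, the two functions agree $\mm$-a.e., and
$\C(f)=J(f)$.
\end{proof}

\begin{remark}[The other tensorization results of \cite{APS}]\label{rem:others}
Since $\C=J$, the energy $\C$ is quadratic whenever $\C_X$ and $\C_Y$ are. Together with \eqref{eq:factor},
this contains \cite[Theorem~3.5]{APS}.

Next, let $\C_c$ and $|\nabla f|_{*,c}$ be the energy and the minimal relaxed slope obtained by relaxing the
cartesian slope. Proposition~\ref{prop:upper} gives $\C_c\leq J$. If $\C_c(f)<\infty$, then $|\nabla f|_{*,c}$ is
the $L^2$ limit of $|\nabla f_n|_c$ for some $f_n\to f$ which are Lipschitz on bounded sets. As
$g_{f_n}\leq|\nabla f_n|_c$, the argument of \eqref{eq:fatou} gives $g_f\leq|\nabla f|_{*,c}$. Hence $\C_c=J=\C$ and
$|\nabla f|_{*,c}=g_f=|\nabla f|_*$, which is \cite[Theorem~3.2]{APS}.

Finally, infinite measures are allowed in Theorem~\ref{thm:main}. So it applies directly to $X\times\R$, the
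case used in \cite[Section~5]{APS} for the area formula.
\end{remark}

\section{Appendix: proof of Proposition~\ref{prop:ug}}

We use the discrete path method of Eriksson-Bique \cite{EB}, which has its roots in \cite{Chee} and is shorter
for Lipschitz $u$. Let $M\geq1$ be a bound for $|u|$ and $G$. Fix $\zeta\in\Lb(X)$ with $0\leq\zeta\leq1$ and
$\zeta=1$ on the support of $u$, and call $B$ the support of $\zeta$.

\smallskip
{\bf Step 1.} \emph{Construction of the approximations.} Given $\eps\in(0,1)$, Lusin's theorem and inner
regularity provide compact sets $K_1\subset K_2\subset\dots\subset B$ with $G|_{K_1}$ continuous and
$\mm(B\setminus K_j)\leq4^{-j}\eps^2$. The function
$$
g:=\eps+G\chi_{K_1}+M\sum_{j\geq1}\chi_{X\setminus K_j}\geq G
$$
is lower semicontinuous, has compact sublevel sets, and satisfies $\|g-G\|_{L^2(B)}\leq\eps(\mm(B)^{1/2}+M)$. The
bounded continuous functions $g_n(x):=n\wedge\inf_{x'}\bigl(g(x')+nd(x,x')\bigr)$ satisfy
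$\eps\leq g_n\uparrow g$. Set
$$
u_n(x):=\inf\Bigl\{u(x_m)+\sum_{k=0}^{m-1}g_n(x_k)\,d(x_k,x_{k+1}):\ m\geq0,\ x_0=x,\
d(x_k,x_{k+1})\leq\frac1n\Bigr\}.
$$
Then $-M\leq u_n\leq u_{n+1}\leq u$, and $u_n(x)\leq u_n(x')+g_n(x)d(x,x')$ whenever $d(x,x')\leq1/n$. Thus $u_n$
is Lipschitz and $|\nabla u_n|\leq g_n\leq g$.

\smallskip
{\bf Step 2.} \emph{We have $u_n(x)\to u(x)$ for every $x$.} Choose a chain attaining $u_n(x)$ up to $1/n$, and
let $\ell_n$ be the sum of its steps. Define $\gamma^n:[0,\infty)\to X$ by resting at $x_k$ for a time
$d(x_k,x_{k+1})$, for $k=0,\dots,m-1$ in turn, and at $x_m$ from time $\ell_n$ on. Then $\gamma^n_0=x$ and
\begin{equation}\label{eq:chain}
d(\gamma^n_s,\gamma^n_t)\leq|s-t|+\frac1n,\qquad
u(\gamma^n_{\ell_n})+\int_0^{\ell_n}g_n(\gamma^n_t)\,dt\leq u_n(x)+\frac1n .
\end{equation}
The integral is at most $C:=2M+1$, so that $\ell_n\leq C/\eps$.

Let $0<\kappa<n$ and $t\in[0,\ell_n]$. Either $t\leq2C/\kappa$, or there is $s\in[t-2C/\kappa,t]$ with
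$g_n(\gamma^n_s)<\kappa$. In the latter case $\gamma^n_s$ is within $\kappa/n$ of $\{g\leq\kappa\}$, by the
definition of $g_n$. So the whole image of $\gamma^n$ is within $2C/\kappa+(\kappa+1)/n$ of the compact set
$\{x\}\cup\{g\leq\kappa\}$. Since $\kappa$ is arbitrary, the sequence $(\gamma^n_t)_n$ is totally bounded for
every $t\geq0$.

By completeness, a diagonal argument on rational times and the first bound in \eqref{eq:chain}, there is a
subsequence along which $\ell_n\to\ell$ and $\gamma^n$ converges locally uniformly to a $1$-Lipschitz curve
$\gamma$ with $\gamma_0=x$. Along it, $\liminf_ng_n(\gamma^n_t)\geq\sup_jg_j(\gamma_t)=g(\gamma_t)$. Hence
\eqref{eq:chain}, Fatou's lemma and \eqref{eq:ug} give
$$
\lim_{n\to\infty}u_n(x)\geq u(\gamma_\ell)+\int_0^\ell g(\gamma_t)\,dt\geq u(x).
$$

\smallskip
{\bf Step 3.} \emph{Conclusion.} By dominated convergence, $\zeta u_n\to u$ and
$|u_n||\nabla\zeta|\to|u||\nabla\zeta|=0$ in $L^2(X,\mm)$. Since
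$|\nabla(\zeta u_n)|\leq\zeta g+|u_n||\nabla\zeta|$ (with $\zeta g:=0$ where $\zeta=0$), property (R2) gives
$|\nabla u|_*\leq\zeta g$. Letting $\eps\downarrow0$ we obtain $|\nabla u|_*\leq\zeta G\leq G$ $\mm$-a.e. in $X$.
\qed

\end{document}
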